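\documentclass[12pt,reqno]{amsart}

\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\sP}{\mathcal{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Inner matrices, interpolation, and CR maps]
{Inner matrices, interpolation, and CR maps of spheres of high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\epsilon>0$ and all large $N$, we construct a polynomial proper map
from the unit ball of $\C^2$ to the unit ball of $\C^N$ whose degree is at
least $N^{7/4-\epsilon}$. D'Angelo conjectured that the degree of a rational
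proper map between these balls is at most $2N-3$, and Meylan proved that it is
at most $N(N-1)/2$. Thus the conjecture is false, and Meylan's bound is correct
up to a factor of $N^{1/4+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction} \label{section:intro}

Our aim is to show that a CR map of spheres can have far higher degree than any
monomial map with the same source and target. Like Lebl~\cite{Lebl}, we work
with Hermitian forms in place of maps. We allow the forms to have matrix values,
and we pass back to a map only in the last step.

Let $\bB_N$ be the unit ball of $\C^N$ and $S^{2N-1}$ its boundary. The
\emph{degree} of a rational map is the largest degree occurring in its numerator
and denominator once common factors are removed. Two proper maps of balls are
\emph{spherically equivalent} if they differ by automorphisms of the source and
the target, and equivalent rational maps have equal degrees.
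Forstneri\v{c}~\cite{Forstneric} proved that a proper holomorphic map
$\bB_2\to\bB_N$ that is smooth enough up to the boundary is rational, with
degree bounded in terms of $N$. We may therefore define, for $N \geq 2$,
\begin{equation}
d(N):=\max\{\deg f \mid f\colon\bB_2\to\bB_N \text{ is rational and proper}\}.
\end{equation}
Determining $d(N)$ is one of the basic problems of the subject. D'Angelo
conjectured that $d(N)=2N-3$, see \cite{DAngelo:book,DKR}. The conjecture is
based on the case of \emph{monomial maps}, whose components are multiples of
monomials.

\begin{thm}[D'Angelo--Kos--Riehl~\cite{DKR}] \label{thm:dkr}
A monomial proper map $\bB_2\to\bB_N$ has degree at most $2N-3$, and this degree
is attained for every $N\geq2$.
\end{thm}

Lebl and Peters~\cite{LeblPeters} proved the corresponding sharp bound for
monomial maps in higher source dimensions. There has been good reason to expect
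that general maps behave like monomial ones. Up to equivalence, every rational
proper map $\bB_2\to\bB_3$ is monomial (Faran~\cite{Faran}), and so is every map
of degree two (Lebl~\cite{Lebl}). Maps of degree three need not be
monomial~\cite{FHJZ,Degree3}, but Hu, Shi, and Yuan~\cite{HSY} recently
confirmed that $d(4)=5$. For general $N$ the known upper bound is quadratic; its
extension to higher source dimensions is in~\cite{DL}.

\begin{thm}[Meylan~\cite{Meylan}] \label{thm:meylan}
For all $N\geq2$ we have $d(N)\leq N(N-1)/2$.
\end{thm}

To our knowledge, the literature contains no map of degree greater than $2N-3$.
We prove that the true order of growth is much closer to the upper bound.

\begin{thm} \label{thm:main}
For every $\epsilon>0$ and all sufficiently large $N$, there is a polynomial
proper map $f\colon\bB_2\to\bB_N$ with
\begin{equation}
\deg f\geq N^{7/4-\epsilon}.
\end{equation}
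\end{thm}

Together with Theorem~\ref{thm:meylan}, this gives
\begin{equation} \label{exponents}
\frac74\leq\liminf_{N\to\infty}\frac{\log d(N)}{\log N}
\leq\limsup_{N\to\infty}\frac{\log d(N)}{\log N}\leq2 .
\end{equation}
In particular the conjecture fails for all large $N$, already for polynomial
maps, and no estimate $d(N)\leq CN^\gamma$ with $\gamma<7/4$ is possible. By
Theorem~\ref{thm:dkr}, when $\epsilon<3/4$ and $N$ is large our maps are not
equivalent to monomial maps.

\begin{remark}
We do not determine the exact exponent in \eqref{exponents}, and we do not treat
source dimensions greater than two.
\end{remark}

Let us describe the proof. Call a polynomial matrix \emph{inner} if it is an
isometry at each point of $S^3$. The \emph{cost} of a polynomial matrix is the
least number of rows of an inner matrix from which it can be obtained by taking
constant linear combinations of rows. We show in \S~\ref{section:inner} that a
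diagonal matrix of $l$ monomials of degree $K$ yields a map of spheres of degree
at least $lK$, whose target dimension is essentially the cost of the matrix.

Such a diagonal matrix is contained in the matrix
\begin{equation} \label{introT}
p\longmapsto\Bigl(\tbinom{K}{a}^{1/2}\,p(a)\,z_1^az_2^{K-a}\Bigr)_{0\leq a\leq K},
\end{equation}
where $p$ runs over the polynomials in one variable of degree less than $l$.
This matrix has only $K+1$ rows, and on the sphere its Hermitian form agrees
with a form whose degree does not depend on $K$. Its cost is therefore at most
$K+c(l)$, where $c(l)$ measures the complexity of the second form. Taking $K$
comparable to $c(l)$ gives a map of degree about $lN$, with $N$ comparable to
$c(l)$.

The exponent thus depends on the size of $c(l)$. Direct interpolation
(\S~\ref{section:binomial}), combined with an estimate for diagonal matrices
(\S~\ref{section:diagonal}), gives $c(l)\leq l^{2+o(1)}$ and the exponent $3/2$.
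The main step, in \S~\ref{section:high}, lowers this to $l^{4/3+o(1)}$ for a
monomial multiple of \eqref{introT}. We cut the form into about $l^{2/3}$ forms
of the same kind, each of size about $l^{2/3}$. We then represent all of them
together for essentially the price of one.

Several ingredients have precedents. Catlin and D'Angelo~\cite{CD} proved that
a polynomial map of norm less than one on the sphere can be completed to a map
of spheres, and the cost is a way of counting the components needed.
Lemmas~\ref{lemma:rules} and~\ref{lemma:chain} are versions of the cascade and
feedback connections of linear systems theory, and are related to D'Angelo's
partial tensor product~\cite{DAngelo:poly}. Section~\ref{section:binomial} rests
on the classical formula for the moments of the Bernstein
polynomials~\cite{Lorentz}. Computing many products at once, by storing the
factors as values of two polynomials at distinct nodes, is the idea of the
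packed secret sharing of Franklin and Yung~\cite{FY}. The proof of
Theorem~\ref{thm:main} is self-contained.

\section{Hermitian forms and inner matrices} \label{section:inner}

A \emph{polynomial matrix} is a matrix with entries in $\C[z_1,z_2]$. We regard
it as a linear map depending on $z=(z_1,z_2)$, and we write $A^*$ for the
conjugate transpose. A polynomial matrix $U$ is \emph{inner} if
\begin{equation}
U(z)^*U(z)=I\qquad\text{for all } z\in S^3 .
\end{equation}
The \emph{cost} $\nu(A)$ of a polynomial matrix $A$ is the least $N$ such that
\begin{equation}
A=MU
\end{equation}
for a constant matrix $M$ and an inner matrix $U$ with $N$ rows. If there is no
such factorization, we put $\nu(A)=\infty$. No bound on the norm of $M$ is
required. Since an inner matrix is injective on the sphere, $\nu(A)$ is at least
the number of columns of $A$.

A polynomial is a $1\times1$ matrix, and in that case the cost has the following
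meaning.

\begin{lemma} \label{lemma:map}
If $\varphi$ is a nonconstant polynomial and $\nu(\varphi)\leq N$, then there is
a polynomial proper map $\bB_2\to\bB_N$ of degree at least $\deg\varphi$.
\end{lemma}

\begin{proof}
Write $\varphi=MU$. After appending zeros, $U$ is a polynomial map
$\C^2\to\C^N$ taking $S^3$ to $S^{2N-1}$. Since $\varphi$ is a linear
combination of its components, $\deg U\geq\deg\varphi>0$. By the maximum
principle $U$ takes $\bB_2$ into $\bB_N$, and so it is proper.
\end{proof}

We need three lemmas for estimating the cost. In their proofs we may assume that
the costs on the right-hand sides are finite.

\begin{lemma} \label{lemma:rules}
Let $A$ and $B$ be polynomial matrices of compatible sizes.
\begin{enumerate}[(i)]
\item The cost of $A$ does not increase if we multiply $A$ on the left by a
constant matrix, permute its rows or columns, or pass to a submatrix. Moreover,
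$\nu(I_m)=m$ and $\nu(z_iI_m)\leq2m$.
\item Both $A\oplus B$ and
$\left[\begin{smallmatrix}A\\B\end{smallmatrix}\right]$ have cost at most
$\nu(A)+\nu(B)$.
\item $\nu(AB)\leq\nu(A)+\nu(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Operations on rows change only the constant factor, and deleting or permuting
columns of an inner matrix leaves it inner. The matrices $I_m$ and
$\left[\begin{smallmatrix}z_1I_m\\z_2I_m\end{smallmatrix}\right]$ are inner.
This proves (i).

Write $A=MU$ and $B=M'U'$, where $U$ and $U'$ are inner with $\nu(A)$ and
$\nu(B)$ rows. Then $U\oplus U'$ is inner, and so is
$2^{-1/2}\left[\begin{smallmatrix}U\\U'\end{smallmatrix}\right]$ when the
numbers of columns agree. This proves (ii).

For (iii), choose $\delta>0$ with $\delta\norm{M'}\leq1$. The matrix
\begin{equation}
\begin{bmatrix}
\delta\,UM'U'\\
(I-\delta^2M'^*M')^{1/2}\,U'
\end{bmatrix}
\end{equation}
is inner and has $\nu(A)+\nu(B)$ rows. Multiplying its upper block by
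$\delta^{-1}M$ gives $AB$.
\end{proof}

The cost of a direct sum can be much smaller than the sum of the costs. The next
lemma passes this saving on to products.

\begin{lemma} \label{lemma:chain}
Let $A_1,\ldots,A_k$ be $m\times m$ polynomial matrices, and let $Y$ be the
block column with blocks
\begin{equation}
I_m,\quad A_1,\quad A_2A_1,\quad\ldots,\quad A_k\cdots A_2A_1 .
\end{equation}
Then $\nu(Y)\leq\nu(A_1\oplus\cdots\oplus A_k)+2m$.
\end{lemma}

\begin{proof}
Write $A_1\oplus\cdots\oplus A_k=MU$, where $U$ is inner with the least possible
number $N$ of rows. Choose $\delta>0$ with $\delta\norm{M}<1$, so that
$H=(I-\delta^2M^*M)^{1/2}$ is invertible. Given $v_0\in\C^m$, put
\begin{equation}
v_j=\delta^jA_j\cdots A_1v_0,\qquad v=(v_0,\ldots,v_{k-1}).
\end{equation}
Then $(v_1,\ldots,v_k)=\delta MUv$. On the sphere we therefore have
\begin{equation}
\norm{HUv}^2=\norm{v}^2-\norm{\delta MUv}^2=\norm{v_0}^2-\norm{v_k}^2 .
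\end{equation}
Thus $v_0\mapsto(HUv,v_k)$ is an inner polynomial matrix with $N+m$ rows.
Applying $\delta MH^{-1}$ to its first part gives $(v_1,\ldots,v_k)$. Hence $Y$
without its first block has cost at most $N+m$. By Lemma~\ref{lemma:rules},
restoring that block adds at most $m$.
\end{proof}

Finally, the cost of $A$ can be estimated from its number of rows and from its
Hermitian form on the sphere. The degree of $A$ plays no role.

\begin{lemma} \label{lemma:exchange}
Let $A$, $B$, $C$ be polynomial matrices with $A^*A=C^*B$ on $S^3$. If $A$ has
$r$ rows, then
\begin{equation}
\nu(A)\leq r+\nu(B)+\nu(C).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:rules} there is an inner matrix $U$ with at most
$\nu(B)+\nu(C)$ rows such that $B=MU$ and $C=M'U$ for constant $M$ and $M'$. Let
$H=\frac12(M'^*M+M^*M')$. Since $A^*A$ is Hermitian, $A^*A=U^*HU$ on the sphere.
For small $\delta>0$ the matrix $I-\delta^2H$ is positive definite, and
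\begin{equation}
\begin{bmatrix}
\delta A\\
(I-\delta^2H)^{1/2}\,U
\end{bmatrix}
\end{equation}
is inner.
\end{proof}

\section{Binomial sums} \label{section:binomial}

Put $x=\abs{z_1}^2$ and $y=\abs{z_2}^2$, so that $x+y=1$ on the sphere. For a
polynomial $R(a,b)$ with complex coefficients and an integer $K\geq0$, define
\begin{equation}
E_K[R]:=\sum_{a+b=K}\binom{K}{a}x^ay^b\,R(a,b),
\end{equation}
the sum being over nonnegative integers. We also write $\alpha=(a,b)$ and
$\abs{\alpha}=a+b$, so that $x^ay^b=\abs{z^\alpha}^2$. By $\bar R$ we mean the
polynomial obtained by conjugating the coefficients of $R$.

Let $(a)_i=a(a-1)\cdots(a-i+1)$ be the falling factorial, with $(a)_0=1$. When
$a+b=K$, $a\geq i$, and $b\geq j$, we have
$\binom{K}{a}(a)_i(b)_j=(K)_{i+j}\binom{K-i-j}{a-i}$. Hence
\begin{equation} \label{shift}
E_K\bigl[(a)_i(b)_j\,R(a,b)\bigr]
=(K)_{i+j}\,x^iy^j\,E_{K-i-j}\bigl[R(a+i,b+j)\bigr]
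\qquad\text{for } i+j\leq K .
\end{equation}
For $i+j>K$ the left-hand side is zero.

\begin{lemma} \label{lemma:interp}
For all integers $K,D\geq0$ there are real constants $c_\alpha$,
$\abs{\alpha}\leq D$, such that
\begin{equation}
E_K[R]=\sum_{\abs{\alpha}\leq D}c_\alpha\,\abs{z^\alpha}^2\,R(\alpha)
\end{equation}
for every $z\in S^3$ and every polynomial $R$ of degree at most $D$.
\end{lemma}

\begin{proof}
Fix $z\in S^3$. Then $E_\kappa[1]=1$ for every $\kappa\geq0$, and so
\eqref{shift} gives
\begin{equation}
E_\kappa\bigl[(a)_i(b)_j\bigr]=(\kappa)_{i+j}\,x^iy^j .
\end{equation}
This also holds when $\kappa<i+j$, as both sides vanish. The products
$(a)_i(b)_j$ with $i+j\leq D$ span the polynomials of degree at most $D$.
Therefore $E_\kappa[R]$ is a polynomial in $\kappa$ of degree at most $D$.
Lagrange interpolation gives
\begin{equation}
E_K[R]=\sum_{\kappa=0}^D\lambda_\kappa E_\kappa[R],
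\end{equation}
with real numbers $\lambda_\kappa$ that depend only on $\kappa$, $K$, and $D$.
Take $c_{(a,b)}=\lambda_{a+b}\binom{a+b}{a}$.
\end{proof}

The constants depend on neither $z$ nor $R$. We may thus apply the lemma, one
point at a time, to polynomials $R$ whose coefficients depend on $z$. The
constants can be negative, which Lemma~\ref{lemma:exchange} permits.

\section{Diagonal matrices of monomials} \label{section:diagonal}

For an integer $s\geq1$, let $\Delta(s)$ be the largest cost of a diagonal
matrix that has at most $s^2$ rows and whose diagonal entries are monomials
$z^\alpha$ with $\abs{\alpha}\leq s$. The function $\Delta$ is nondecreasing.
Such a matrix is a product of $s$ diagonal matrices with diagonal entries among
$1$, $z_1$, $z_2$. Lemma~\ref{lemma:rules} therefore gives
\begin{equation} \label{trivial}
s^2\leq\Delta(s)\leq2s^3 .
\end{equation}
We will show that the lower bound is nearly correct. We repeatedly use the fact
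that for $D\geq4$ there are $(D+1)(D+2)/2\leq D^2$ indices $\alpha$ with
$\abs{\alpha}\leq D$.

\begin{lemma} \label{lemma:power}
Let $1\leq r\leq s$ and $0\leq h\leq s$ be integers. Then for $i=1,2$,
\begin{equation}
\nu(z_i^hI_{r^2})\leq6s^2+18\,\Delta(4r).
\end{equation}
\end{lemma}

\begin{proof}
By symmetry take $i=1$. If $h<r$, the cost is at most $\Delta(r)$, so assume
$h\geq r$.

Let $L_0,\ldots,L_{r-1}$ be the Lagrange polynomials for the nodes
$0,\ldots,r-1$. For $\beta\in\{0,\ldots,r-1\}^2$ put
$L_\beta(\alpha)=L_{\beta_1}(\alpha_1)L_{\beta_2}(\alpha_2)$. Let $G_K$ be the
matrix with rows indexed by $\abs{\alpha}\leq K$, columns indexed by $\beta$,
and entries
\begin{equation}
L_\beta(\alpha)\,z^{\alpha-\beta}.
\end{equation}
An entry vanishes unless, for each $j$, either $\alpha_j=\beta_j$ or
$\alpha_j\geq r$. In particular $G_K$ is a polynomial matrix.

First we estimate the cost of $G_{4r}$. Divide its rows into four blocks
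according to the set $J=\{j\mid\alpha_j\geq r\}$. In the block belonging to $J$,
the entries are
\begin{equation}
\Bigl(\prod_{j\in J}z_j^{\alpha_j-r}\Bigr)\;L_\beta(\alpha)\;
\Bigl(\prod_{j\in J}z_j^{r-\beta_j}\Bigr).
\end{equation}
So the block has the form $XMX'$, where $M$ is constant and $X$, $X'$ are
diagonal matrices of monomials, each of cost at most $\Delta(4r)$. By
Lemma~\ref{lemma:rules},
\begin{equation} \label{Glow}
\nu(G_{4r})\leq8\,\Delta(4r).
\end{equation}

Next we estimate the cost of $G_{2s}$. Let $A$ be obtained from $G_{2s}$ by
multiplying row $\alpha$ by $\binom{\abs{\alpha}}{\alpha_1}^{1/2}$. Take
$z\in S^3$ with $z_1z_2\neq0$. For $v\in\C^{r^2}$ put
$P_v=\sum_\beta v_\beta z^{-\beta}L_\beta$. This is a polynomial in $\alpha$ of
degree less than $2r$, and the components of $G_Kv$ are $z^\alpha P_v(\alpha)$.
Applying Lemma~\ref{lemma:interp} with $D=4r$ to each $K\leq2s$, and adding, we
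find real constants $c_\alpha$ such that
\begin{equation}
\langle Av,Av'\rangle=\sum_{K=0}^{2s}E_K\bigl[P_v\bar P_{v'}\bigr]
=\sum_{\abs{\alpha}\leq4r}c_\alpha\abs{z^\alpha}^2P_v(\alpha)\overline{P_{v'}(\alpha)} .
\end{equation}
That is, $A^*A=G_{4r}^*\operatorname{diag}(c_\alpha)\,G_{4r}$, and by continuity
this holds on the whole sphere. The matrix $A$ has $(s+1)(2s+1)\leq6s^2$ rows.
Lemma~\ref{lemma:exchange} and \eqref{Glow} give
\begin{equation} \label{Ghigh}
\nu(G_{2s})\leq\nu(A)\leq6s^2+16\,\Delta(4r).
\end{equation}

Finally, let $G'$ be the square submatrix of $G_{2s}$ formed by the rows
$\alpha=\gamma+(h-r,0)$ with $\gamma\in\{0,\ldots,r-1\}^2$. These rows are
present, since $\abs{\alpha}\leq h+r-2\leq2s$. We have
\begin{equation}
G'=z_1^{h-r}\,ZMZ^{-1},\qquad
Z=\operatorname{diag}(z_1^{\gamma_1}),\qquad
M_{\gamma\beta}=L_{\beta_1}(\gamma_1+h-r)\,\delta_{\gamma_2\beta_2}.
\end{equation}
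The constant matrix $M$ is invertible, because a polynomial of degree less than
$r$ is determined by its values at $r$ distinct points. Hence
\begin{equation}
z_1^hI_{r^2}=Z\,M^{-1}\,(z_1^rZ^{-1})\,G' .
\end{equation}
Both $Z$ and $z_1^rZ^{-1}$ are diagonal matrices of monomials of cost at most
$\Delta(r)$. The lemma now follows from \eqref{Ghigh} and
Lemma~\ref{lemma:rules}.
\end{proof}

\begin{prop} \label{prop:diagonal}
As $s\to\infty$ we have $\Delta(s)=s^{2+o(1)}$.
\end{prop}

\begin{proof}
Let $X$ be a matrix as in the definition of $\Delta(s)$, and let $1\leq r\leq s$.
Writing the exponents in base two, we factor $X$ into at most $2\log_2(2s)$
diagonal matrices. Up to a permutation, each factor has the form
$I_{m'}\oplus z_i^hI_m$ with $m+m'\leq s^2$ and $h\leq s$. Cut $z_i^hI_m$ into
at most $2(s/r)^2$ diagonal blocks of size at most $r^2$. By
Lemmas~\ref{lemma:rules} and~\ref{lemma:power}, the cost of the factor is at
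most
\begin{equation}
s^2+2(s/r)^2\bigl(6s^2+18\,\Delta(4r)\bigr)
\leq36\,(s/r)^2\bigl(s^2+\Delta(4r)\bigr).
\end{equation}
Consequently
\begin{equation} \label{recursion}
\Delta(s)\leq72\log_2(2s)\,(s/r)^2\bigl(s^2+\Delta(4r)\bigr).
\end{equation}

Define $\theta$ by $2+\theta=\limsup_{s\to\infty}\log\Delta(s)/\log s$. By
\eqref{trivial} we have $0\leq\theta\leq1$. Fix $\delta\in(0,1)$ and take
$r=\lceil s^{1-\delta}\rceil$ in \eqref{recursion}. We obtain
\begin{equation}
2+\theta\leq2\delta+\max\{2,\,(1-\delta)(2+\theta)\},
\end{equation}
that is, $\theta\leq\max\{2\delta,(1-\delta)\theta\}$. If $\theta>0$, this fails
for $\delta<\theta/2$. Hence $\theta=0$.
\end{proof}

\section{A matrix of high degree and low cost} \label{section:high}

Fix integers $k\geq1$ and $K\geq4k^3$, and put
\begin{equation} \label{params}
s=2k^2,\qquad l=ks=2k^3 .
\end{equation}
Thus $K\geq2l$ and $2kl=s^2$. Let $\sP_m$ be the space of polynomials in the
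variable $a$ of degree less than $m$. We identify $\sP_m$ with $\C^m$ by
$p\mapsto(p(0),\ldots,p(m-1))$. Define a $(K+1)\times l$ polynomial matrix $T$
by
\begin{equation} \label{defT}
Tp=\Bigl(\tbinom{K}{a}^{1/2}\,p(a)\,z_1^az_2^{K-a+s}\Bigr)_{0\leq a\leq K},
\qquad p\in\sP_l .
\end{equation}
This is $z_2^s$ times the matrix \eqref{introT}. Its Hermitian form is
\begin{equation} \label{formT}
\langle Tp,Tq\rangle=y^s\,E_K\bigl[p(a)\,\bar q(a)\bigr].
\end{equation}
Applying Lemma~\ref{lemma:interp} to \eqref{formT} as it stands would produce
about $l^2$ terms. We first rewrite the form so that about $s^2$ terms suffice.
Note that $s^2$ is comparable to $l^{4/3}$.

\begin{prop} \label{prop:T}
We have $\nu(T)\leq K+1+8\,\Delta(5s)$.
\end{prop}

\begin{proof}
Let $p,q\in\sP_l$ and $z\in S^3$.

\smallskip
\emph{Step 1. We cut the form into $s$ small pieces.}
The polynomials $(a)_{js}\,a^u$ with $0\leq j<m$ and $0\leq u<s$ have degrees
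$0,\ldots,ms-1$, each occurring once. So they form a basis of $\sP_{ms}$. Since
$q\in\sP_{ks}$ and $(a)_{is}\,p\in\sP_{2ks}$ for $i<k$, we can write uniquely
\begin{equation}
q(a)=\sum_{i=0}^{k-1}(a)_{is}\,q^{i}(a),\qquad
(a)_{is}\,p(a)=\sum_{j=0}^{2k-1}(a)_{js}\,p^{ij}(a),
\end{equation}
with $q^i,p^{ij}\in\sP_s$ (the superscripts are indices). The falling factorials
have real coefficients, and therefore
\begin{equation} \label{cut}
p(a)\,\bar q(a)=\sum_{i=0}^{k-1}\sum_{j=0}^{2k-1}(a)_{js}\,p^{ij}(a)\,\bar q^{\,i}(a).
\end{equation}
There are $2k^2=s$ pairs $(i,j)$. List them as $(i_t,j_t)$ for $t=0,\ldots,s-1$,
and put
\begin{equation}
p_t(a)=p^{i_tj_t}(a+j_ts),\qquad q_t(a)=q^{i_t}(a+j_ts).
\end{equation}
The maps $p\mapsto p_t$ and $q\mapsto q_t$ are linear maps $\sP_l\to\sP_s$ that
do not depend on $z$. As $j_ts<2l\leq K$, we may apply \eqref{shift} to each
term of \eqref{cut}. This gives
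\begin{equation} \label{pieces}
\langle Tp,Tq\rangle
=\sum_{t=0}^{s-1}(K)_{j_ts}\;x^{j_ts}y^s\,E_{K-j_ts}\bigl[p_t(a)\,\bar q_t(a)\bigr].
\end{equation}

\smallskip
\emph{Step 2. We move the pieces to distinct lines $a+b=K_t$.}
Put
\begin{equation}
K_t=K-j_ts+t .
\end{equation}
Since $K_t\equiv K+t\pmod s$, the numbers $K_0,\ldots,K_{s-1}$ are distinct.
Since $K_t\geq t$, we have $(K_t)_t\neq0$, and \eqref{shift} gives
\begin{equation}
E_{K_t}\bigl[(b)_t\,p_t(a)\,\bar q_t(a)\bigr]
=(K_t)_t\;y^t\,E_{K-j_ts}\bigl[p_t(a)\,\bar q_t(a)\bigr].
\end{equation}
Define monomials $m_t$ and real constants $\mu_t$ by
\begin{equation}
m_t=z_1^{j_ts}z_2^{s-t},\qquad\mu_t=\frac{(K)_{j_ts}}{(K_t)_t}.
\end{equation}
Then \eqref{pieces} becomes
\begin{equation} \label{moved}
\langle Tp,Tq\rangle
=\sum_{t=0}^{s-1}\mu_t\abs{m_t}^2\,E_{K_t}\bigl[(b)_t\,p_t(a)\,\bar q_t(a)\bigr].
\end{equation}

\smallskip
\emph{Step 3. We combine all the pieces into one product.}
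Let $\Lambda_0,\ldots,\Lambda_{s-1}$ be the Lagrange polynomials for the nodes
$K_0,\ldots,K_{s-1}$. They are real and have degree $s-1$. Define
\begin{equation} \label{PQ}
\begin{aligned}
P(a,b)&=\sum_{t=0}^{s-1}\mu_t\,\Lambda_t(a+b)\,(b)_t\;m_t\,p_t(a),\\
Q(a,b)&=\sum_{t=0}^{s-1}\Lambda_t(a+b)\;m_t\,q_t(a).
\end{aligned}
\end{equation}
As polynomials in $(a,b)$ they have degrees at most $3s$ and $2s$. The monomials
$m_t$ have large degree in $z$, but they enter only as coefficients.

On the line $a+b=K_t$, only the term with index $t$ survives in each sum in
\eqref{PQ}. Hence the term with index $t$ in \eqref{moved} is exactly
$E_{K_t}[P\bar Q]$. Apply Lemma~\ref{lemma:interp} with $D=5s$ to each $K_t$,
and add. We obtain real constants $c_\alpha$, independent of $p$, $q$, and $z$,
such that
\begin{equation} \label{packed}
\langle Tp,Tq\rangle=\sum_{t=0}^{s-1}E_{K_t}[P\bar Q]
=\sum_{\abs{\alpha}\leq5s}c_\alpha\,z^\alpha P(\alpha)\;\overline{z^\alpha Q(\alpha)} .
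\end{equation}
The formulas
\begin{equation}
Bp=\bigl(c_\alpha z^\alpha P(\alpha)\bigr)_{\abs{\alpha}\leq5s},\qquad
Cq=\bigl(z^\alpha Q(\alpha)\bigr)_{\abs{\alpha}\leq5s}
\end{equation}
define polynomial matrices, and \eqref{packed} says that $T^*T=C^*B$ on the
sphere.

\smallskip
\emph{Step 4. We estimate the costs of $B$ and $C$.}
We have $B=X_2M_2X_1M_1Y$, where the factors, in the order in which they act,
are as follows.
\begin{enumerate}[(i)]
\item $Yp=(z_1^{js}p)_{0\leq j<2k}$. Apply Lemma~\ref{lemma:chain} to $2k-1$
copies of $z_1^sI_l$. Their direct sum has fewer than $2kl=s^2$ rows, so
$\nu(Y)\leq\Delta(s)+2l\leq2\Delta(s)$ by \eqref{trivial}.
\item $M_1$ is the constant matrix that, for each $t$, applies the linear map
$p\mapsto p_t$ to the block with index $j_t$. Thus
$M_1Yp=(z_1^{j_ts}p_t)_{0\leq t<s}$, a vector in $(\sP_s)^s=\C^{s^2}$.
\item $X_1$ multiplies the block with index $t$ by $z_2^{s-t}$, which gives
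$(m_tp_t)_{0\leq t<s}$. It is diagonal with $s^2$ rows, and
$\nu(X_1)\leq\Delta(s)$.
\item $M_2$ is the constant matrix that takes $(m_tp_t)_t$ to
$(c_\alpha P(\alpha))_{\abs{\alpha}\leq5s}$ according to \eqref{PQ}.
\item $X_2=\operatorname{diag}(z^\alpha)_{\abs{\alpha}\leq5s}$, and
$\nu(X_2)\leq\Delta(5s)$.
\end{enumerate}
By Lemma~\ref{lemma:rules},
\begin{equation}
\nu(B)\leq\nu(X_2)+\nu(X_1)+\nu(Y)\leq4\,\Delta(5s).
\end{equation}
The matrix $C$ factors in the same way with different constant matrices, so
$\nu(C)\leq4\,\Delta(5s)$ as well. Since $T$ has $K+1$ rows,
Lemma~\ref{lemma:exchange} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}} \label{section:proof}

We first turn the matrix $T$ into a map of spheres.

\begin{prop} \label{prop:finite}
Let $k\geq1$ and $K\geq4k^3$ be integers, and let
\begin{equation}
N=K+3+8\,\Delta(10k^2).
\end{equation}
There is a polynomial proper map $\bB_2\to\bB_N$ of degree at least $2k^3K$.
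\end{prop}

\begin{proof}
Let $s$, $l$, and $T$ be as in \eqref{params} and \eqref{defT}. The coordinates
on $\sP_l$ are the values $p(0),\ldots,p(l-1)$. Hence the first $l$ rows of $T$
form a diagonal matrix. After rescaling these rows and using
Proposition~\ref{prop:T}, we find that
\begin{equation}
\nu\Bigl(\bigoplus_{a=0}^{l-1}z_1^az_2^{K-a+s}\Bigr)
\leq\nu(T)\leq K+1+8\,\Delta(10k^2).
\end{equation}
Apply Lemma~\ref{lemma:chain} with $m=1$ and keep only the last row. It follows
that the monomial
\begin{equation}
\varphi=\prod_{a=0}^{l-1}z_1^az_2^{K-a+s}
\end{equation}
has cost at most $N$. Its degree is $l(K+s)\geq2k^3K$, so
Lemma~\ref{lemma:map} provides the map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $0<\epsilon<3/4$. Given $N$, put
\begin{equation}
k=\bigl\lceil N^{1/4-\epsilon/3}\bigr\rceil,\qquad
K=N-3-8\,\Delta(10k^2).
\end{equation}
By Proposition~\ref{prop:diagonal},
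\begin{equation}
\Delta(10k^2)=k^{4+o(1)}=N^{1-4\epsilon/3+o(1)}=o(N).
\end{equation}
Also $k^3=o(N)$. So for all large $N$ we have $K\geq N/2\geq4k^3$.
Proposition~\ref{prop:finite} gives a polynomial proper map $\bB_2\to\bB_N$ of
degree at least
\begin{equation}
2k^3K\geq k^3N\geq N^{7/4-\epsilon}. \qedhere
\end{equation}
\end{proof}

\begin{remark}
The gap between $7/4$ and $2$ comes from the term
$\Delta(5s)=l^{4/3+o(1)}$ in Proposition~\ref{prop:T}. If that term could be
replaced by $l^{1+o(1)}$, the argument of this section would give
$d(N)=N^{2-o(1)}$. We do not know whether this is possible.
\end{remark}

\end{document}
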